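\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[british]{babel}
\usepackage{geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\dist}{dist}

\title{Spanning hypercubes in dense graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for large $d$, every graph $G$ on $n=2^d$ vertices with $\delta(G)\ge(3/4+\eps)n$ contains the $d$-dimensional hypercube as a spanning subgraph. This answers a question of Erd\H{o}s. We also show that edge density $p$ forces a hypercube in graphs of order $O(2^d)$ if $p>1/2$, and of order $(1/p+o(1))^d$ otherwise. Both results come from a blow-up lemma for the hypercube.
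\end{abstract}

\maketitle

\section{Introduction}

A central aim of extremal graph theory is to understand which spanning subgraphs are forced by a minimum degree condition. Dirac~\cite{Dir} settled this for Hamilton cycles. The Bandwidth Theorem of B\"ottcher, Schacht and Taraz~\cite{BST} gives a far more general answer. In the bipartite case, it says that an $n$-vertex graph $G$ with $\delta(G)\ge(1/2+\eps)n$ contains every $n$-vertex bipartite graph of bounded maximum degree and sublinear bandwidth.

The same authors asked what happens when the degrees grow with $n$. There are results for graphs of bounded arrangeability~\cite{BTW} and, in the almost spanning setting, of bounded degeneracy~\cite{Lee}. Lang and Sanhueza-Matamala~\cite{LS} reached logarithmic average degree by finding spanning blow-ups of cycles with clusters of size $\Theta(\log n)$, and Wang and Wei~\cite{WW} extended this to powers of cycles. These blow-ups have only logarithmic bandwidth, and passing to sublinear bandwidth is raised as a problem in~\cite{LS}.

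The classical test case is the \emph{hypercube} $Q_d$, whose vertices are the elements of $\{0,1\}^d$, adjacent when they differ in one coordinate. It has $n=2^d$ vertices, is regular of degree $\log_2 n$, and has bandwidth $\Theta(n/\sqrt{\log n})$~\cite{Har}. Alon and F\"uredi~\cite{AF} found spanning cubes in random graphs of density above $1/2$, and Riordan~\cite{Rio} lowered this to $1/4$. For arbitrary host graphs, Erd\H{o}s~\cite{Erd} asked whether there is a constant $c>0$ such that $\delta(G)>(1-c)n$ forces a spanning cube. The Sauer--Spencer theorem~\cite{SS} gives $1/(2d)$ in place of $c$, and we know of no earlier bound of larger order. We answer the question affirmatively.

\begin{theorem}\label{thm:main}
For every $\eps>0$, there is $d_0$ such that, for all $d\ge d_0$, every graph $G$ on $n=2^d$ vertices with $\delta(G)\ge(3/4+\eps)n$ contains $Q_d$.
\end{theorem}

The method also applies under a density condition alone.

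\begin{theorem}\label{thm:density}
For all $p,\eps>0$, there is $C$ such that, for all $d$, every graph with edge density at least $p$ and at least $C\max\{2,\,1/p+\eps\}^d$ vertices contains $Q_d$.
\end{theorem}

For $p>1/2$ and small $\eps$, this is optimal up to the value of $C$. Conlon, Fox and Sudakov~\cite{CFS} obtained a bound of order $(2/p)^d$. For $p=1/2$, Tikhomirov~\cite{Tik} improved it to $2^{(2-c)d}$ with $c\approx0.037$, whereas Theorem~\ref{thm:density} gives $2^{(1+o(1))d}$. It also follows that the $r$-colour Ramsey number of $Q_d$ is at most $(r+o(1))^d$.

For two colours, a recent manuscript of OpenAI~\cite{OAI} proves the Burr--Erd\H{o}s conjecture that this Ramsey number is $O(2^d)$. That argument uses the absence of a cube in both colours and gives no density or spanning statement. Conversely, we do not recover its linear bound.

Our proof builds on dependent random choice~\cite{FS}. Three of its ideas also appear in~\cite{OAI}, and we do not claim them: sampling from the conditional distribution of a hidden tuple of host vertices, attaching such tuples to centres in the cube by a local rule, and balancing loads with Kakutani's theorem. No result of~\cite{OAI} is used. Our height function is a simple relative of Lipschitz percolation~\cite{DDGHS}.

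We do not determine the best constant in Theorem~\ref{thm:main}. Two disjoint cliques show that it is at least $1/2$.

\begin{question}
What is the infimum of all $\delta$ such that, for large $d$, minimum degree $\delta2^d$ forces $Q_d$ in graphs on $2^d$ vertices?
\end{question}

\section{Proof of the main results}

Both theorems follow from Lemma~\ref{lem:blow-up} below, which takes the place of the Blow-up Lemma~\cite{KSS}. We first fix some terminology.

A vertex of $Q_d$ is \emph{even} or \emph{odd} according to its number of ones. We write $N(\cdot)$ for common neighbourhoods in the host graph. A pair $(A,B)$ of disjoint vertex sets is \emph{$\eps$-regular} if all $A'\subseteq A$ and $B'\subseteq B$ with $|A'|\ge\eps|A|$ and $|B'|\ge\eps|B|$ span a density within $\eps$ of that of $(A,B)$. In a hierarchy $a\gg b\gg\dotsb$, each constant is sufficiently small in terms of those to its left. Asymptotic notation refers to $d\to\infty$ with all constants fixed, and \emph{whp} means with probability $1-o(1)$.

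Let $w_0(x)$ be the number of ones among the first $\lfloor\sqrt d\rfloor$ coordinates of $x\in Q_d$. Given pairwise disjoint vertex sets, called \emph{clusters}, a \emph{schedule} is a sequence of pairs of clusters $(A_j,B_j)$ for $0\le j\le\lfloor\sqrt d\rfloor$. It \emph{assigns} each odd vertex $v$ to $A_{w_0(v)}$ and each even vertex $u$ to $B_{w_0(u)}$.

\begin{lemma}[Cube blow-up lemma]\label{lem:blow-up}
Let $\gamma\gg\eps$ and $\eps,\kappa\gg1/d$, and let $\gamma\le p\le1$. Let $G$ be a graph with a schedule whose clusters have sizes between $\max\{\kappa2^d,(1/p+\gamma)^d\}$ and $e^{d/\gamma}$. Suppose that the following hold.
\begin{enumerate}[\upshape(a)]
\item The pair $(A_j,B_{j'})$ is $\eps$-regular with density at least $p$ whenever $|j-j'|\le1$.
\item Each cluster $V$ is assigned at most $|V|$ vertices, of which at most $(1-\gamma)|V|$ are even.
\item If $V$ is assigned an odd vertex, then there is a cluster $V'$ in which every vertex of $V$ has at least $p|V'|$ neighbours. Moreover, all but $\eps|V|$ of the odd vertices $v$ assigned to $V$ are \emph{main}, meaning that $B_j=V'$ whenever $|j-w_0(v)|\le1$.
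\end{enumerate}
Then $G$ contains $Q_d$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eps\gg\gamma\gg\eps_0\gg1/d$. The Regularity Lemma~\cite{Sze} gives a partition $V_0,\dots,V_s$ of $V(G)$, where $s$ is even and bounded in terms of $\eps_0$. Here $|V_0|\le\eps_0n$, the other parts have equal size, and each of them forms an $\eps_0$-regular pair with all but $\eps_0s$ of them. Define a graph $R$ on $[s]$ whose edges are the regular pairs of density at least $1/2+3\gamma$.

If some numbers in $[0,1]$ have mean at least $3/4+\eps/2$, then a proportion of at least $1/2+\eps/2$ of them exceed $1/2+3\gamma$. Hence $\delta(R)>s/2$. So $R$ has a perfect matching $i\mapsto i'$, and any two of its vertices have a common neighbour.

Split the range of $w_0$ into $s$ consecutive intervals, each accounting for $(1/s+o(1))n$ vertices of the cube. On the $i$th interval, use the pair $(V_i,V_{i'})$. For $i<s$, change the last two of these pairs to $(V_i,V_j)$ and $(V_{i+1},V_j)$, where $j$ is a common neighbour of $i$ and $i+1$. All pairs mentioned in (a) are then edges of $R$. Each $V_i$ is assigned $m_i=(1/s+o(1))n$ vertices, of which a proportion $1/2+o(1)$ are even, and all but $o(n)$ odd vertices are main.

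It remains to adjust the clusters. Say that a vertex \emph{fits} $i$ if it has at least $(1/2+2\gamma)|V_{i'}|$ neighbours in $V_{i'}$. By the averaging above, every vertex fits more than $s/2$ indices, and at least $(1/2+\eps/2)n$ vertices fit any given index. By regularity, all but $\eps_0|V_i|$ vertices of $V_i$ fit $i$.

Set $r=\lceil\sqrt{\eps_0}\,n/s\rceil$. Keep in each $V_i$ a random set of $m_i-r$ vertices that fit $i$, and let $U$ consist of the $rs$ vertices not kept. Apart from at most $2\eps_0n$ exceptions, each vertex lies in $U$ with probability $(1+O(\sqrt{\eps_0}))\sqrt{\eps_0}$. So whp more than half of $U$ fits any given index. By Hall's theorem, we can give $r$ fitting vertices of $U$ to each cluster.

Now $|V_i|=m_i$, and each cluster has changed by an $O(\sqrt{\eps_0})$ proportion. Thus Lemma~\ref{lem:blow-up} applies with $p=1/2+\gamma$, $\kappa=1/(2s)$ and regularity parameter $\eps_0^{1/5}$.
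\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Let $p,\eps\gg\gamma\gg\eps_0\gg1/C_0\gg1/d$. Smaller values of $d$ are covered by the K\H{o}v\'ari--S\'os--Tur\'an theorem~\cite{KST} after enlarging $C$. Put $m=\max\{2,1/p+\eps\}^d$, and pass to a subgraph on $\lceil C_0m\rceil$ vertices with density at least $p$. The Regularity Lemma gives an $\eps_0$-regular pair $(A,B)$ of density at least $p-\gamma$ with $|A|,|B|\ge2m$. Delete from $A$ the at most $\eps_0|A|$ vertices with fewer than $(p-2\gamma)|B|$ neighbours in $B$. Now apply Lemma~\ref{lem:blow-up} to the constant schedule $(A,B)$, with $p-2\gamma$ and $2\eps_0$ in place of $p$ and $\eps$.
\end{proof}

The rest of the paper proves Lemma~\ref{lem:blow-up}. Here is an outline. We embed the even vertices first. An odd vertex $v$ may then hope for about $p^d|V|$ candidates, which is exponentially many. The danger is that different odd vertices receive the same candidates.

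To avoid this, we give each odd vertex a set of random host vertices, called its \emph{anchors}. Each even vertex is mapped to a common neighbour of the anchors of its neighbours. Anchors are shared, so that an even vertex sees few of them, but each serves only a tiny part of the cube. Now consider the distribution of an anchor of $v$ conditioned on the images of the neighbours of $v$. It is supported on the candidates for $v$, and on average it is as evenly spread as the anchors are. It also has few heavy atoms, provided that each anchor of $v$ shrinks the options of its neighbours by a factor of no more than about $1/p$.

We ensure this last property in two ways. For most vertices, the anchors are drawn from the neighbourhood of a few uniformly random \emph{pins}. This keeps every host vertex within reach, but fails with a small probability. Near a failure, we use \emph{tilting}, which is much more reliable but favours dense spots of the host graph. A \emph{height} function decides which method is used and how many anchors are involved. We set this up in \S\ref{sec:setup}, and embed the even and odd vertices in \S\ref{sec:even} and \S\ref{sec:odd}.

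\section{Tools}

We often use the following fact. If $(A,B)$ is $\eps$-regular with density $p'$ and $A'\subseteq A$ has size at least $\eps|A|$, then all but $2\eps|B|$ vertices of $B$ have $(p'\pm\eps)|A'|$ neighbours in $A'$.

\subsection*{Concentration}
A family of random variables is \emph{$\chi$-split} if it can be partitioned into $\chi$ independent families. This holds if the variables are functions of independent inputs and each shares an input with fewer than $\chi$ others. For a $\chi$-split family with $0\le X_i\le c_i$ and sum $X$, Janson~\cite{Jan} proved that
\begin{equation}\label{eq:janson}
\Pr(|X-\E X|\ge a)\le2\exp\Big(-2a^2\big/\big(\chi\textstyle\sum_ic_i^2\big)\Big).
\end{equation}
For Hall's condition, we need to control all subsets of a cluster at once.

\begin{lemma}[Uniform concentration]\label{lem:uniform}
Let $(\mu_i)$ be a finite $\chi$-split family of random measures on an $m$-set $V$. Suppose that $\mu_i(y)\le\theta\le1$ and $\sum_i\E\mu_i(y)\le\Lambda$ for all $y\in V$, where $\Lambda\ge1$. Let $\psi$ be $L$-Lipschitz with $\psi(0)=0$, and put $X_W=\sum_i\psi(\mu_i(W))$. Then
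\[
\E\max_{\emptyset\ne W\subseteq V}\frac{|X_W-\E X_W|}{|W|}=O\big(\chi L\sqrt{\theta\Lambda}\log^2(2m)\big),
\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
By the triangle inequality, we may assume that $\chi=1$. Let $\sigma_i$ be independent uniform signs. The contraction principle~\cite[Theorem~4.12]{LT} states that $\E\sup_{t}|\sum_i\sigma_i\psi(t_i)|\le2L\,\E\sup_t|\sum_i\sigma_it_i|$, where $t$ ranges over any bounded set of vectors. Together with symmetrisation, it gives
\[
\E\max_{|W|\le j}|X_W-\E X_W|\le4L\,\E\max_{|W|\le j}\Big|\sum_i\sigma_i\mu_i(W)\Big|\le4Lj\,\E\max_y\Big|\sum_i\sigma_i\mu_i(y)\Big|.
\]
For each $y$, the last sum has independent centred terms bounded by $\theta$ and variance at most $\theta\Lambda$. By Bernstein's inequality, the last expectation is $O(\sqrt{\theta\Lambda}\log(2m))$. Now divide by $j$ and sum over the powers of two up to $2m$.
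\end{proof}

\subsection*{Sharing anchors}
The next lemma lets neighbouring vertices share most of their anchors.

\begin{lemma}[Sphere covers]\label{lem:cover}
Let $1/4\ge\rho\gg1/C\gg1/D$ with $C$ divisible by $4$, and let $\lambda$ be an integer with $\rho C\lambda\ge100\log D$. There are random $\lambda$-sets $I(f)\subseteq\mathbb N$, for $f\in Q_D$, such that each integer lies in at most $\binom{D}{\lceil\rho D\rceil}$ of them and, for each $f$,
\[
\Pr\Big(\Big|\bigcup_{\dist(f,f')\le1}I(f')\Big|>C\lambda\Big)\le e^{-\rho C^2\lambda/20}.
\]
\end{lemma}

\begin{proof}
Let $z_1,z_2,\dots$ be independent uniform vertices of $Q_D$, and put $r=\lceil\rho D\rceil$. Say that $i$ \emph{serves} $f$ if $\dist(z_i,f)=r$. Let $I(f)$ consist of the first $\lambda$ indices that serve $f$. The first assertion is immediate.

Fix $f$. Only indices $i$ with $\dist(z_i,f)\in\{r-1,r+1\}$ serve neighbours of $f$. Call the first $C\lambda/2$ such indices \emph{early}. Given its distance, each of them independently serves a uniformly random set of $D-r+1$ or $r+1$ neighbours. A neighbour is \emph{late} if fewer than $\lambda$ early indices serve it. If there are fewer than $g=C/4$ late neighbours, then the union has size at most $C\lambda/2+g\lambda+\lambda\le C\lambda$.

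Fix a set of $g$ neighbours, and let $X$ count those served by one early index. By comparison with the binomial distribution~\cite[Theorem~4]{Hoe}, we have $\E e^{-X}\le(1-\rho+\rho/e)^g\le e^{-\rho g/2}$. So there are $g$ late neighbours with probability at most $D^ge^{g\lambda}e^{-\rho gC\lambda/4}\le e^{-\rho gC\lambda/5}$.
\end{proof}

\subsection*{Dependent random choice}
We use a version that controls ratios of common neighbourhoods. Let $T$ be a $K$-set partitioned into $T_1,\dots,T_r$, and let $F$ be a vertex set. For a tuple $\ba=(a_i)_{i\in T}$ of vertices and $S\subseteq T$, let $Z^S$ be the proportion of $F$ adjacent to all $a_i$ with $i\notin S$. Put $Z=Z^\emptyset$ and $\vartheta_S=\max_j|S\cap T_j|/|T_j|$. We call $\ba$ \emph{$(q,\xi)$-smooth} if
\[
Z\ge q^{\vartheta_SK}e^{-\xi}Z^S\qquad\text{for all }S\subseteq T.
\]

\begin{lemma}[Tilting]\label{lem:tilt}
Let $A_1,\dots,A_r$ be vertex sets such that at least half of the vertices of $F$ have at least $q|A_j|$ neighbours in every $A_j$. For every $t\in\mathbb N$ and $\xi>0$, there are $A_j'\subseteq A_j$ with $\prod_j(|A'_j|/|A_j|)^{|T_j|}\ge(q^K/8)^t$ and the following property. If the $a_i$ are independent, and uniform in $A_j'$ for $i\in T_j$, then $\ba$ fails to be $(q,\xi)$-smooth with probability at most $2^{K+1}(2e^{-\xi})^t$.
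\end{lemma}

\begin{proof}
Take $A'_j=A_j\cap N(\pi)$ for a uniformly random $\pi\in F^t$. Let $\phi(\pi)$ be the product in the statement, and let $g(\pi)$ be the failure probability. Below, $\ba$ is drawn uniformly from the original sets $A_j$.

By Jensen's inequality, $\Phi:=\E\phi=\E Z^t\ge(q^K/2)^t$. Similarly,
\[
\E(Z^S)^t=\E\prod_j\big(|A'_j|/|A_j|\big)^{|T_j\setminus S|}\le\E\phi^{1-\vartheta_S}\le\Phi^{1-\vartheta_S}.
\]
Therefore
\[
\E[\phi g]=\E\big[Z^t\one_{\ba\text{ is not smooth}}\big]\le\sum_S\big(q^{\vartheta_SK}e^{-\xi}\big)^t\Phi^{1-\vartheta_S}\le2^K(2e^{-\xi})^t\Phi.
\]
Now choose $\pi$ with probability proportional to $\phi(\pi)$. Then $\phi<\Phi/4$ has probability at most $1/4$, and $g>2^{K+1}(2e^{-\xi})^t$ has probability at most $1/2$.
\end{proof}

\section{Anchors and heights}\label{sec:setup}

From now on, we work in the setting of Lemma~\ref{lem:blow-up}. We may assume that $\gamma\le1/10$. Introduce constants
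\[
\gamma\gg\zeta\gg\beta\gg\rho\gg1/M\gg1/C\gg1/\Delta\gg\alpha\gg\eta\gg\eps,
\]
where $M$, $C/4$ and $\Delta$ are integers. Set $q=p-\eps$, $k=\lceil\zeta CM\rceil$, $\Gamma=e^{\beta d}$ and $\theta=e^{-\zeta d}$. For integers $c$ and $h\ge1$, put
\begin{gather*}
\lambda_c=\big\lceil\zeta^2(1+1/M)^{\max\{c,0\}}\log d\big\rceil,\qquad\xi_h=\zeta M\lambda_{h-1},\\
K_h=10CM\zeta^2(1+1/M)^h\log d.
\end{gather*}
Let $H$ be least with $\gamma^{-3K_H}\ge\Gamma^{1/10}$. Then $H=O(\log d)$ and
\begin{equation}\label{eq:constants}
\gamma^{-3K_2}\le d^{k/100},\qquad\gamma^{-3K_H}\le\Gamma^{1/5},\qquad MK_H\ge10d,\qquad\xi_1\ge10\log d.
\end{equation}
The letter $m$ always denotes the size of the cluster under discussion. By assumption,
\begin{equation}\label{eq:room}
\alpha\theta m\ge\big(e^{\gamma^2/4}/p\big)^d.
\end{equation}

\subsection*{Slots and cells}
Divide the first $(k+1)\lfloor\sqrt d\rfloor$ coordinates into $k+1$ consecutive chunks of equal length. We call these coordinates \emph{horizontal} and the other $D$ coordinates \emph{vertical}. Neighbours in the cube are horizontal or vertical accordingly. For $x\in Q_d$, let $w(x)=(w_0,\dots,w_k)$ list the numbers of ones in the chunks, and let $f(x)\in Q_D$ be the vertical part. A \emph{fibre} is a set of all vertices with a given horizontal part. The number $n_w$ of vertices with $w(x)=w$ is at most $2^dd^{-k/5}$.

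Define sets of \emph{classes} by $\cC_0=\{1-M,\dots,0\}$ and $\cC_h=\{h,\dots,h+M-1\}$ for $1\le h\le H$. For each class $c$, apply Lemma~\ref{lem:cover} with $\lambda_c$ to obtain sets $I_c(f)$. By Markov's inequality, we can fix them so that, for every $c$, the union in that lemma exceeds $C\lambda_c$ for at most an $e^{-\rho C^2\lambda_c/40}$ proportion of all $f$.

The \emph{type} of $w$ in class $c$ is
\[
\tau_c(w)=\big(c,\,w_0,\,\lfloor(w_1+c)/M\rfloor,\dots,\lfloor(w_k+c)/M\rfloor\big),
\]
and its cluster is $A_{w_0}$. The shift by $c$ ensures that a step in one of the last $k$ chunks changes the type in few classes. A \emph{slot} is a pair consisting of a type and an integer. For odd $v$ and even $u$, put
\begin{align*}
S_h(v)&=\{(\tau_c(w(v)),i)\colon c\in\cC_h,\ i\in I_c(f(v))\}&&(0\le h\le H),\\
T_h(u)&=\textstyle\bigcup_{v\sim u}\big(S_{h-1}(v)\cup S_h(v)\big)&&(1\le h\le H).
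\end{align*}

A \emph{cell} is a pair $(w,h)$ with $1\le h\le H$. It has two kinds of types, for $c\in\cC_{h-1}\cup\cC_h$.
\begin{itemize}
\item The types $\tau_c(w)$ have \emph{quota} $C\lambda_c$.
\item All other types $\tau_c(w')$ with $\|w-w'\|_1=1$ have quota $\lambda_c$. There are at most $4M+4k$ of these.
\end{itemize}
Every slot of $T_h(u)$ has a type of the cell $(w(u),h)$. We call $(u,h)$ \emph{crowded} if $T_h(u)$ exceeds some quota. Since all horizontal neighbours of $u$ have vertical part $f(u)$, this can only happen for the first kind of type. So in each fibre, $(u,h)$ is crowded for at most a $\frac12e^{-MK_h}$ proportion of the even vertices. If $(u,h)$ is not crowded, we add private slots to $T_h(u)$ until all quotas are met exactly.

The sum $K$ of the quotas of a cell $(w,h)$ is at most $K_h$. For $h\ge2$, all relevant $\lambda_c$ lie between $\lambda_{h-1}$ and $3\lambda_{h-1}$. Hence, for $S\in\{S_{h-1}(v),S_h(v)\}$ with $w(v)=w$,
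\begin{equation}\label{eq:quota}
\frac KC\le\Big(1+\frac3M+\frac{3(4M+4k)}{CM}\Big)|S|\le(1+14\zeta)|S|.
\end{equation}
By the choice of $\Delta$, each cell has at most $\Delta$ types, each type belongs to at most $\Delta$ cells, and each quota is at least $K/\Delta$.

\subsection*{Pools, pins and anchors}
Each cell $(w,h)$ with $h\ge2$ has a \emph{field} $F_{w,h}\subseteq B_{w_0}$ containing at least half of $B_{w_0}$. For $h\ge3$, the field is the whole cluster. The fields with $h=2$ will be chosen in \S\ref{sec:even}.

Colour the cells with $h\ge2$ using $\Delta^2$ colours, so that cells sharing a type get different colours. Choose integers $t_1,\dots,t_{\Delta^2}$ in reverse order, each large in terms of $\Delta$ and those already chosen. Every type $\tau$ has a \emph{pool} $A_\tau$, which is initially its cluster. We process the colours in increasing order. At a cell $(w,h)$ of colour $r$, apply Lemma~\ref{lem:tilt} to its field, its quotas and the current pools of its types, with $q$, $\xi_h$ and $t_r$. Replace these pools by the resulting subsets, selected by a fixed rule. Each pool retains at least a $(\gamma/4)^{\Delta t_r}$ proportion in this step. So the pools keep relative size at least $\sqrt\alpha$, and regularity justifies each application. The pools of classes $c\le0$ never change.

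Next, choose independent uniform \emph{pins} $\pi_w\in B_{w_0}$. The pin $\pi_w$ is \emph{attached} to the types of the cell $(w,1)$. Let $P_\tau$ be the set of vertices of $A_\tau$ adjacent to all pins attached to $\tau$. If there are fewer than $(\gamma/2)^\Delta|A_\tau|$ such vertices, put $P_\tau=A_\tau$ instead. In either case, $|P_\tau|\ge\alpha m$.

Given the pins, each slot $i$ of type $\tau$ independently receives an \emph{anchor} $a_i$, uniform in $P_\tau$. Finally, each anchor of class $0$ is independently \emph{erased} with probability $e^{-\sqrt d}$, that is, replaced by a symbol $\star$ which counts as adjacent to everything.

For a type $\tau$ to which $\pi_w$ is attached, let $P^w_\tau$ be the set of vertices of $A_\tau$ adjacent to all other attached pins. Let $\deg_\tau(b)$ be the proportion of $P^w_\tau$ adjacent to $b$. Define $F_{w,1}$ as the set of $b\in B_{w_0}$ such that, for all these $\tau$, the value $\deg_\tau(b)$ is within $\eps$ of the density between the two clusters concerned. If $|P^w_\tau|<(\gamma/2)^{\Delta-1}|A_\tau|$ for one of these $\tau$, put $F_{w,1}=\emptyset$ instead.

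The set $F_{w,1}$ does not depend on $\pi_w$. If it is non-empty, it misses at most $2\Delta\eps m$ vertices of $B_{w_0}$. If it contains $\pi_w$, then $P_\tau=P^w_\tau\cap N(\pi_w)$. Exposing the pins one at a time, regularity gives
\begin{equation}\label{eq:gate}
\Pr(\pi_w\notin F_{w,1})\le\sqrt\eps.
\end{equation}

\subsection*{Distributions for the even vertices}
Suppose that $(u,h)$ is not crowded. Write $w=w(u)$ and $T=T_h(u)$, and let $S\subseteq T$. We define weights $\omega^S$ on $B_{w_0}$. Put $\omega^S(b)=0$ unless $b\in F_{w,h}$ and $b$ is adjacent to all anchors of $T\setminus S$. For such $b$, put
\[
\omega^S(b)=1\quad(h\ge2),\qquad\qquad\omega^S(b)=\prod_{i\in T\setminus S,\ a_i\ne\star}\frac1{\deg_{\tau(i)}(b)}\quad(h=1),
\]
where $\tau(i)$ is the type of $i$. Let $Z^S$ be the average of $\omega^S$, taken over $F_{w,h}$ if $h\ge2$ and over $B_{w_0}$ if $h=1$. If $Z^S>0$, let $\nu^S_{u,h}$ be the probability measure proportional to $\omega^S$. It does not depend on the anchors in $S$. We omit $S$ when it is empty.

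A pair $(u,h)$ is \emph{bad} in each of the following cases:
\begin{itemize}
\item it is crowded;
\item $h\ge2$ and the anchors of $T$ are not $(q,\xi_h)$-smooth;
\item $h=1$ and $\pi_w\notin F_{w,1}$;
\item $h=1$, and $Z<e^{-\xi_1}$ or $Z<e^{-\xi_1}Z^S$ for some $S\in\{S_0(v),S_1(v)\}$ with $v\sim u$.
\end{itemize}

\begin{lemma}[Cost of an anchor]\label{lem:cost}
Suppose that $(u,h)$ is not bad.
\begin{enumerate}[\upshape(i)]
\item For all $S\subseteq T$, we have $\nu^S_{u,h}\le\gamma^{-3K_h}/m$ and $\nu_{u,h}\le\gamma^{-3K_h}\nu^S_{u,h}$ pointwise.
\item If $v$ is a vertical neighbour of $u$ and $S\in\{S_{h-1}(v),S_h(v)\}$, then $\nu_{u,h}\le(e^{\sqrt\zeta}/p)^{|S|}\nu^S_{u,h}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $h\ge2$, we have $\omega\le\omega^S\le1$ and $Z\ge q^Ke^{-\xi_h}$. For $h=1$, we have $\omega\le q^{-|S|}\omega^S\le q^{-K}$ and $Z\ge e^{-\xi_1}$. This gives (i), as $q\ge\gamma/2$.

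For (ii), note that $\xi_h\le\zeta|S|$. If $h=1$, the ratio $\nu_{u,h}/\nu^S_{u,h}$ is at most $q^{-|S|}e^{\xi_1}$. If $h\ge2$, then $\vartheta_S=1/C$, so the ratio is at most $q^{-K/C}e^{\xi_h}$. We conclude with~\eqref{eq:quota}.
\end{proof}

For $h=1$, the weights are likelihoods. Condition on all pins except $\pi_w$, and suppose that $F_{w,1}\ne\emptyset$. Let $\E_0$ refer to the model in which anchors are drawn from $P^w_\tau$ instead of $P_\tau$, with the same erasures. For every function $g\ge0$ of $\pi_w$ and the anchors $\ba$ of $T\setminus S$,
\begin{equation}\label{eq:bayes}
\E\big[\one_{\pi_w\in F_{w,1}}\,g(\pi_w,\ba)\big]=\E_0\frac1m\sum_b\omega^S(b)\,g(b,\ba).
\end{equation}
In particular, $\E_0Z^S\le1$. Moreover, given $\ba$ and the event $\pi_w\in F_{w,1}$, the pin $\pi_w$ has distribution $\nu^S_{u,1}$.

\subsection*{Heights}
The \emph{height} of an even vertex $u$ is
\[
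h(u)=\max\Big(\{1\}\cup\big\{h'+1-\tfrac12\dist(u,u')\colon(u',h')\text{ is bad}\big\}\Big).
\]
If $h(u)\le H$, then $(u,h(u))$ is not bad, and we put $\nu_u=\nu_{u,h(u)}$. Otherwise, $h(u)=H+1$ and we put $\nu_u=0$. The height of an odd vertex is $h(v)=\max_{u\sim v}h(u)-1$. Even vertices at distance $2$ differ in height by at most $1$. So $h(u)\in\{h(v),h(v)+1\}$ for all $u\sim v$.

\begin{lemma}[Heights are small]\label{lem:heights}
Fix any fields. Let $u$ and $v$ be uniformly random even and odd vertices of given fibres.
\begin{enumerate}[\upshape(i)]
\item We have $\Pr(h(u)\ge2)\le2\sqrt\eps$ and $\Pr(h(u)\ge h)\le e^{-MK_h/3}$ for $3\le h\le H+1$.
\item We have $\Pr(h(v)>0)\le\eps^{1/3}$.
\item Let $i\in S_0(v)$ be a slot of class $0$, and let $y$ be a host vertex. The probability that $a_i=y$ and that $h(v)>0$ before or after erasing $a_i$ is at most $\eps^{1/3}/m$.
\end{enumerate}
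\end{lemma}

\begin{proof}
Consider a cell $(w,h)$ with $h\ge2$ and colour $r$. After it has been processed, later colours and pins leave at least a proportion $\phi=(\gamma/4)^{\Delta(1+t_{r+1}+\dots+t_{\Delta^2})}$ of each pool. So, whatever the pins, smoothness fails with probability at most $\phi^{-K}2^{K+1}(2e^{-\xi_h})^{t_r}$. Since $K\le K_h\le20C\xi_h/\zeta$, the choice of $t_r$ makes this at most $\frac12e^{-MK_h}$. Hence $(u,h)$ is bad with probability at most $e^{-MK_h}$.

For $h=1$, equation~\eqref{eq:bayes} gives
\begin{equation}\label{eq:plain}
\Pr\big(\pi_w\in F_{w,1},\ Z<e^{-\xi_1}Z^S\big)\le e^{-\xi_1}\E_0Z^S\le d^{-10},
\end{equation}
and the same holds with $1$ in place of $Z^S$. So outside the event in~\eqref{eq:gate}, the pair $(u,1)$ is bad with probability at most $d^{-5}$.

Now $h(u)\ge h\ge2$ requires a bad pair $(u',h')$ with $\dist(u,u')\le2(h'-h+1)$. If $h'=1$, then $h=2$ and $u'=u$. The remaining possibilities have total probability at most
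\[
\sum_{h'\ge\max\{2,h-1\}}(d+1)^{2(h'-h+1)}e^{-MK_{h'}}\le2e^{-MK_{h-1}}\le e^{-MK_h/3},
\]
because $MK_{h'+1}-MK_{h'}=K_{h'}\ge10\log d$. This proves (i). Part (ii) follows by summing over the neighbours of $v$, which have at most $2k+3$ different values of $w$.

For (iii), we go through the same events. Given the pins and all other anchors, $a_i=y$ has probability at most $1/(\alpha m)$. This handles all events that do not involve $a_i$. These include the events~\eqref{eq:plain} after erasure, to which~\eqref{eq:bayes} applies with $i$ omitted. For the events~\eqref{eq:plain} before erasure, we use $\E_0[\one_{a_i=y}Z^S]\le1/(q|P^w_\tau|)\le1/(\alpha m)$. The total is at most $(2(2k+3)\sqrt\eps+o(1))/(\alpha m)$.
\end{proof}

\subsection*{Locality}
Given the fields and pins, $h(u)$ and $\nu_u$ are determined by the anchors of the sets $T_h(u')$ with $\dist(u,u')\le2H$. These are at most $\Gamma$ anchors. Conversely, each anchor influences at most $\binom D{\lceil\rho D\rceil}2^{d-D}(d+1)^{2H+1}\le\Gamma$ even vertices.

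The only fields and pins that affect $h(u)$, $\nu_u$ or the distribution of these anchors have indices within distance $O(\log d)$ of $w(u)$. Call a variable $X_w$ \emph{local} if it depends only on fields and pins within such a distance of $w$. If the fields are fixed or independent, then a family of local variables is $(\log d)^{O(1)}$-split. So~\eqref{eq:janson} and $n_w\le2^dd^{-k/5}$ show that, for local $X_w\in[0,d^{k/100}]$,
\begin{equation}\label{eq:local}
\Pr\Big(\Big|\sum_wn_w(X_w-\E X_w)\Big|\ge2^d/d\Big)\le e^{-d^2}.
\end{equation}
This allows a union bound over $e^{O(d)}$ such families.

\section{The even vertices}\label{sec:even}

We first show that the measures $\nu_u$ overload no host vertex.

\begin{lemma}[Even loads]\label{lem:loads}
The fields can be fixed so that whp no even vertex has height $H+1$ and $\sum_u\nu_u(y)\le1-\gamma/2$ for all host vertices $y$.
\end{lemma}

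\begin{proof}
By Lemma~\ref{lem:heights}(i) and~\eqref{eq:constants}, whp no even vertex has height $H+1$. By Lemma~\ref{lem:cost}(i), the vertices of height at least $3$ contribute at most $\sum_{h\ge3}|\{u\colon h(u)=h\}|\,\gamma^{-3K_h}/(\kappa2^d)$ to any load. This bound does not depend on $y$ and has expectation $o(1)$.

By~\eqref{eq:bayes}, we have $\E[\one_{h(u)=1}\nu_u(y)]\le1/m$. So by (b), the vertices of height $1$ contribute at most $1-\gamma$ in expectation.

For height $2$, we choose the fields $F_{w,2}$ independently at random. Let $L_w(y)$ be the expected contribution to $y$ of the vertices $u$ with $w(u)=w$ and $h(u)=2$. For any fixed fields, this measure is supported on $F_{w,2}$ and has mass at most $\sqrt\eps\,n_w$, by Lemma~\ref{lem:heights}(i).

Fix the distributions of all fields other than $F_{w,2}$. Given non-negative prices on $B_{w_0}$, let $F_{w,2}$ be the cheaper half. Every price in it is at most twice the average. By the minimax theorem, there is therefore a distribution for $F_{w,2}$ under which $L_w(y)\le2\sqrt\eps\,n_w/m$ for all $y$. These distributions form a non-empty convex set, which has closed graph as a function of the other distributions. Kakutani's fixed point theorem~\cite{Kak} gives distributions that work for all $w$ at once. Then height $2$ contributes at most $4\sqrt\eps$ in expectation.

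It remains to show concentration for heights $1$ and $2$. Given the fields and pins, the load on $y$ is a sum of at most $2^d$ terms bounded by $d^{k/100}/m$, which are $(\Gamma^2+1)$-split. By~\eqref{eq:janson}, whp all loads are within $o(1)$ of their conditional means. By~\eqref{eq:local}, whp all conditional means are within $o(1)$ of their expectations. So the conclusion holds whp, and hence also for some fixed choice of the fields.
\end{proof}

We fix such fields. Next, we round the measures $\nu_u$ to an injection in a way that keeps much independence. Give each even vertex and each host vertex one of $L=\lceil2^d/\Gamma\rceil$ \emph{labels}. A \emph{block} consists of all even vertices with a given label. We write $\tilde\nu_u$ and $\tilde\nu^S_{u,h}$ for the measures $\nu_u$ and $\nu^S_{u,h}$ conditioned on the host vertices that share the label of $u$.

\begin{lemma}[Labels]\label{lem:labels}
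The labels can be fixed so that the following hold.
\begin{enumerate}[\upshape(i)]
\item Blocks have size at most $\Gamma$, and the neighbours of any odd vertex lie in distinct blocks.
\item For all outcomes of the pins and anchors, all pairs $(u,h)$ that are not bad, and all $S$, the measure $\nu^S_{u,h}$ gives mass $(1\pm1/d)/L$ to every label.
\item Whp, $\sum_u\tilde\nu_u(y)\le1-\gamma/4$ for all host vertices $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose all labels independently and uniformly. By Lemma~\ref{lem:cost}(i) and~\eqref{eq:constants}, the measures in (ii) have atoms of size at most $\Gamma^{-1/2}/L$. Each is determined by $u$, $h$, $S$ and $O(d)$ host vertices, so there are $e^{O(d^2)}$ of them. Chernoff's bound gives (ii).

Similarly, for each outcome as in Lemma~\ref{lem:loads}, whp every $y$ satisfies $\sum_uL\nu_u(y)\le1-\gamma/3$, where $u$ ranges over the block with the label of $y$. Also, whp all blocks have size below $\Gamma-1$, and at most $d^3\Gamma$ even vertices share a label with a vertex at distance $2$. Give these vertices distinct new labels that create no such clash. Each block gains at most one vertex, which adds at most $\Gamma^{-1/2}$ to the sums above. This proves (i) and (iii).
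\end{proof}

Given the pins and anchors, we now choose images $b_u$, independently for each block. Suppose that all vertices of the block have height at most $H$ and that their measures $\tilde\nu_u$ sum to at most $1$ everywhere. Then the Birkhoff--von Neumann theorem gives a random injection $u\mapsto b_u$ on the block with marginals $\tilde\nu_u$. Otherwise, draw $b_u$ from $\tilde\nu_u$ independently, and put $b_u=\star$ if $h(u)=H+1$.

Whp all $b_u$ are distinct host vertices. Moreover, for each odd $v$ with $h(v)<H$, the tuple $(b_u)_{u\sim v}$ has conditional distribution exactly $\prod_{u\sim v}\tilde\nu_u$.

\section{The odd vertices}\label{sec:odd}

Let $v$ be an odd vertex assigned to a cluster $V$. If $h(v)<H$, put $S(v)=S_{h(v)}(v)$. Every $b_u$ with $u\sim v$ is adjacent to all anchors of $S(v)$. Let $\cF_v$ be the information given by the pins, the height $h(v)$, the anchors outside $S(v)$ and the images $(b_u)_{u\sim v}$. For $y\in V$, define
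\[
\mu_v(y)=\E\left[\frac{|\{i\in S(v)\colon a_i=y\}|}{|S(v)|}\ \middle|\ \cF_v\right],\qquad\mu^*_v(y)=\min\{\mu_v(y),\theta\}.
\]
If $h(v)=H$, both measures are zero. Every $y$ with $\mu_v(y)>0$ is adjacent to all $b_u$ with $u\sim v$. So it suffices to match each $v$ to an unused vertex in the support of $\mu^*_v$.

Given the pins, $\mu_v$ depends only on the anchors that influence the blocks of the neighbours of $v$, and on the random choices in these blocks. So the measures $\mu^*_v$ are $\Gamma^5$-split. Also, $\E[\mu_v(y)\mid\text{pins}]\le H/(\alpha m)$, and at most $m$ vertices are assigned to $V$. Since $\zeta\gg\beta$, Lemma~\ref{lem:uniform} yields the following. For any given $d^2$-Lipschitz function $\psi$ with $\psi(0)=0$, whp all clusters $V$ and all $W\subseteq V$ satisfy
\begin{equation}\label{eq:uniform}
\sum_v\psi(\mu^*_v(W))=\sum_v\E\big[\psi(\mu^*_v(W))\mid\text{pins}\big]\pm|W|/d,
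\end{equation}
where $v$ ranges over the odd vertices assigned to $V$.

\subsection*{Heavy atoms}
Let $Y_v=\{y\colon\mu_v(y)>\theta\}$, so that $|Y_v|\le1/\theta$.

\begin{lemma}[Few heavy anchors]\label{lem:heavy}
Condition on the pins. Let $h<H$ and $J\subseteq S_h(v)$. Let $\cE$ be an event, determined by the anchors, that implies $h(v)=h$. Suppose that on $\cE$ the measure $\prod_{u\sim v}\tilde\nu_u$ is at most $\Lambda$ times a probability measure that depends only on the anchors outside $J$. Then the probability that $\cE$ holds and at least $s$ anchors of $J$ lie in $Y_v$ is at most $\Lambda2^{|J|}(\alpha\theta m)^{-s}$.
\end{lemma}

\begin{proof}
When $h(v)=h$, the set $Y_v$ is a fixed function of $(b_u)_{u\sim v}$ and the anchors outside $J$. At the cost of a factor $\Lambda$, draw the images from the dominating measure and drop the event $\cE$. The anchors of $J$ are then independent of this set and of each other. Each lies in it with probability at most $1/(\alpha\theta m)$.
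\end{proof}

Let $V^*$ be the set of vertices of $V$ that are not images of even vertices.

\begin{lemma}[Many candidates]\label{lem:mass}
Whp, every odd vertex $v$ satisfies $\mu^*_v(V^*)\ge\zeta^2$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:heavy} with $J=S_h(v)$ and $\cE=\{h(v)=h\}$. For $u\sim v$, compare $\tilde\nu_u$ with $\frac12(\tilde\nu^J_{u,h}+\tilde\nu^J_{u,h+1})$, replacing any undefined term by a fixed probability measure. By Lemmas~\ref{lem:cost} and~\ref{lem:labels}(ii), the ratio is at most $4(e^{\sqrt\zeta}/p)^{|J|}$ for vertical neighbours. It is at most $e^{O(|J|)}$ for each of the $O(\sqrt d)$ horizontal neighbours. As $|J|\to\infty$, we can take $\Lambda=(e^{2\sqrt\zeta}/p)^{d|J|}$. By~\eqref{eq:room}, the probability that $h(v)=h$ and at least $(1-2\zeta)|J|$ anchors of $J$ lie in $Y_v$ is at most $e^{-\gamma^2d|J|/8}$.

If $\mu_v(Y_v)\ge1-\zeta$, then this event has conditional probability at least $1/2$ given $\cF_v$. So whp $h(v)<H$ and $\mu_v(Y_v)<1-\zeta$ for all $v$. At most a $1/M$ proportion of the anchors of $S(v)$ are erased. Hence $\mu_v^*(V)\ge\zeta/2$.

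Now condition on pins and anchors as in Lemmas~\ref{lem:loads} and~\ref{lem:labels}(iii), and on the choices in the $d$ blocks that meet the neighbourhood of $v$. This determines $\mu^*_v$. Each block uses up $\mu_v^*$-mass at most $\theta\Gamma$. The remaining blocks are independent, and they use any given vertex with probability at most $1-\gamma/4$. So if $\mu^*_v(V)\ge\zeta/2$, then $\mu^*_v(V^*)$ has mean at least $\gamma\zeta/8-o(1)$. By Chernoff's bound, it falls below $\zeta^2$ with probability $e^{-\Omega(1/(\theta\Gamma))}$.
\end{proof}

\subsection*{Expansion}
We verify Hall's condition in three ranges. The next three lemmas concern all clusters $V$ and all sets $W\subseteq V$ simultaneously. In each of them, $v$ ranges over the odd vertices assigned to $V$, and we write $x=|W|/m$.

\begin{lemma}[Small sets trap few vertices]\label{lem:trap}
Whp, if $x\le\eta$, then at most $|W|$ vertices $v$ satisfy $\mu^*_v(W)\ge\zeta^2$.
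\end{lemma}

\begin{proof}
Let $\psi(z)=\max\{2z/\zeta^2-1,0\}$. This function is convex and increasing, and it vanishes for $z\le\zeta^2/2$. By Jensen's inequality, we may replace $\mu^*_v(W)$ by the proportion of the anchors of $S(v)$ that lie in $W$. This gives
\[
\E\big[\psi(\mu^*_v(W))\mid\text{pins}\big]\le\frac2{\zeta^2}\sum_h2^{|S_h(v)|}(x/\alpha)^{\zeta^2|S_h(v)|/2}\le\frac{2x}{\alpha\zeta^2}\sum_h2^{-|S_h(v)|}=o(x).
\]
Now apply~\eqref{eq:uniform}.
\end{proof}

For the other two ranges, we need to control the cost of a bounded number of anchors. Let $v$ be main, and put $w=w(v)$, $\tau=\tau_0(w)$ and $P=P^w_\tau$. Then $A_\tau=V$, and all pins attached to $\tau$ lie in $V'$. Let $p'\ge p$ be the density of $(V,V')$.

Let $J\subseteq S_0(v)$ be a set of $s=O(1)$ slots of class $0$, with anchors $\ba_J$. Define
\[
R_J=\frac{\one_{\pi_w\in F_{w,1}}}D\sum_u\frac1{\nu^J_{u,1}(N(\ba_J))},
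\]
where $u$ ranges over the vertical neighbours of $v$ for which $(u,1)$ is not crowded. For every $\by\in V^s$, equation~\eqref{eq:bayes} gives $\E[\one_{\pi_w\in F_{w,1}\cap N(\by)}/\nu^J_{u,1}(N(\by))]\le1$, conditionally on the other pins. If $\pi_w\in F_{w,1}$, then $\ba_J=\by$ requires $\by\in P^s$ and $\pi_w\in N(\by)$, and has probability at most $((p'-\eps)|P|)^{-s}$. Therefore, whenever $F_{w,1}\neq\emptyset$,
\begin{equation}\label{eq:R}
\E\big[R_J\one_{\ba_J\in W^s}\mid\text{all pins but }\pi_w\big]\le\left(\frac{|W\cap P|}{(p'-\eps)|P|}\right)^s.
\end{equation}

Call $J$ \emph{cheap} if $h(v)=0$, no anchor of $J$ is erased, and $R_J\le(e^\zeta/p)^s$. Suppose that $J$ is cheap. For a vertical neighbour $u$, the measure $\nu_u$ arises from $\nu^J_{u,1}$ by conditioning on $N(\ba_J)$ and reweighting by factors that vary by at most $e^{\zeta s}$. We apply the AM--GM inequality to the vertical neighbours, Lemma~\ref{lem:cost}(i) to the horizontal ones, and Lemma~\ref{lem:labels}(ii) to all of them. This gives
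\begin{equation}\label{eq:cheap}
\prod_{u\sim v}\tilde\nu_u\le(e^{3\zeta}/p)^{sd}\prod_{u\sim v}\tilde\nu^J_{u,1}.
\end{equation}

\begin{lemma}[Small sets are covered]\label{lem:covered}
Whp, if $x\le\eta$ and $V$ is assigned at least $\gamma m/2$ odd vertices, then at least $|W|$ vertices $v$ satisfy $\mu^*_v(W)>0$.
\end{lemma}

\begin{proof}
Put $\ell=\lceil\alpha^{-2}\rceil$. For each main vertex $v$, consider the first $\ell$ slots $i$ of class $0$ in $S_0(v)$. For $y\in V$, let $\cE_{i,y}$ be the event that $a_i=y$, that $\{i\}$ is cheap, and that $h(v)$ remains $0$ after erasing $a_i$.

We first bound $\Pr(\cE_{i,y})$ from below. Condition on all pins but $\pi_w$, and suppose that $F_{w,1}\ne\emptyset$ and $y\in P$. By (c), this happens with probability at least $\gamma^\Delta-\sqrt\eps$. Using (c) again, together with~\eqref{eq:R} and Markov's inequality, the event that $a_i=y$, $\pi_w\in F_{w,1}$ and $R_{\{i\}}\le e^\zeta/p$ has probability at least
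\[
\frac{(1-e^{-\sqrt d})(p-2\Delta\eps)}{(p'+\eps)|P|}-\frac{pe^{-\zeta}}{(p'-\eps)|P|}\ge\frac{\gamma\zeta}{2m}.
\]
By Lemma~\ref{lem:heights}(iii), it follows that $\Pr(\cE_{i,y})\ge\alpha/m$ on average over each fibre.

The quantities $m\Pr(\cE_{i,y}\mid\text{pins})$ are local and at most $1/\alpha$, and there are at least $\gamma m/3$ main vertices. So by~\eqref{eq:local}, whp the pins satisfy
\begin{equation}\label{eq:lower}
\sum_{v\text{ main}}\sum_i\Pr(\cE_{i,y}\mid\text{pins})\ge\ell\gamma\alpha/4\ge3\qquad\text{for all }y\in V.
\end{equation}

Next, we show that $\Pr(\cE_{i,y}\mid\cF_v)\le\theta$. Consider an outcome of the anchors and of $(b_u)_{u\sim v}$ in which $\cE_{i,y}$ holds. Erasing $a_i$ gives an outcome with the same information $\cF_v$, and this map is injective. By~\eqref{eq:cheap} and~\eqref{eq:room}, the ratio of the two probabilities is at most $e^{\sqrt d}(e^{3\zeta}/p)^d/(\alpha m)\le\theta$, as required.

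Put $z_v=\sum_i\sum_{y\in W}\Pr(\cE_{i,y}\mid\cF_v)$ and $\psi(z)=\min\{M\lambda_0z,1\}$. Since $|S_0(v)|=M\lambda_0\ge\ell$, the previous paragraph gives $M\lambda_0\mu^*_v(W)\ge z_v$. Let $X_v$ count how many of the $\ell$ anchors lie in $W$. Then $z_v\le\E[X_v\mid\cF_v]$, and so
\[
\psi(\mu^*_v(W))\ge\min\{z_v,1\}\ge z_v-\E\big[\max\{X_v-1,0\}\mid\cF_v\big].
\]
Given the pins, the last term has expectation at most $(\ell x/\alpha)^2\le x$. By~\eqref{eq:lower}, the sum on the right of~\eqref{eq:uniform} is thus at least $2|W|$. As $\psi\le1$, the lemma follows.
\end{proof}

\begin{lemma}[Large sets are reached]\label{lem:reached}
Whp, if $x\ge\eta$, then all but $\eta m/2$ vertices $v$ satisfy $\mu^*_v(W)>0$.
\end{lemma}

\begin{proof}
Introduce integers $s$ and $\ell$ with $\eta\gg1/s\gg1/\ell\gg\eps$. For each main vertex $v$, fix disjoint $s$-sets $J_1,\dots,J_\ell$ of slots of class $0$ in $S_0(v)$. Let $\cE_W$ be the event that some $J_j$ is cheap and has all its anchors in $W$.

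First fix $W$, and expose the pins attached to $\tau$ one at a time. By regularity, with probability at least $1-\sqrt\eps$, both $P$ and $P_\tau$ have a $(1\pm\zeta/10)x$ proportion of their vertices in $W$. Apart from this exception, each of the following fails with probability at most $\eta/100$.
\begin{itemize}
\item At least $\frac12\ell(e^{-\zeta/5}x)^s$ of the sets $J_j$ have all their anchors in $W$. This follows from Chebyshev's inequality.
\item The sum of $R_{J_j}$ over these sets is at most $(100/\eta)\,\ell\,(e^{\zeta/5}x/p)^s$. This follows from~\eqref{eq:R} and Markov's inequality.
\end{itemize}
If both hold, then one of these sets has $R_{J_j}\le(200/\eta)(e^{2\zeta/5}/p)^s\le(e^\zeta/p)^s$. Together with Lemma~\ref{lem:heights}(ii), this gives $\Pr(\cE_W)\ge1-\eta/10$ on average over each fibre.

We now make this uniform in $W$. For $\by\in V^{s\ell}$ and $I\subseteq[\ell]$, consider the probability, given the pins, that the anchors of $J_1,\dots,J_\ell$ equal $\by$ and no $J_j$ with $j\in I$ is cheap. Multiplied by $m^{s\ell}$, this is a local variable bounded by $\alpha^{-s\ell}$. Apply~\eqref{eq:local} to all $e^{O(d)}$ pairs $(\by,I)$. Up to an error of $o(1)$ from erasures, the probability that $\cE_W$ fails is a sum of these probabilities, one for each $\by$. So whp the pins satisfy
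\[
\sum_{v\text{ main}}\Pr(\cE_W\text{ fails}\mid\text{pins})\le\eta m/5\qquad\text{for all $W$ with }x\ge\eta.
\]

Condition on such pins. By Lemma~\ref{lem:heavy}, \eqref{eq:cheap} and~\eqref{eq:room}, the probability that some cheap $J_j$ has all its anchors in $Y_v$ is $o(1)$. Moreover, $W\setminus Y_v$ is determined by $\cF_v$. So the probability that $h(v)=0$ and this set contains an anchor of $S(v)$, although $\mu_v(W\setminus Y_v)<d^{-2}$, is at most $M\lambda_0d^{-2}=o(1)$. Hence $\mu^*_v(W)\ge d^{-2}$ with probability at least $\Pr(\cE_W\mid\text{pins})-o(1)$. We finish by applying~\eqref{eq:uniform} with $\psi(z)=\min\{d^2z,1\}$, recalling that at most $\eps m$ vertices are not main.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:blow-up}]
Fix an outcome in which the images $b_u$ are distinct host vertices and the conclusions of Lemmas~\ref{lem:mass}--\ref{lem:reached} hold. Let $V$ be a cluster, and let $O$ be the set of odd vertices assigned to it. By (b), we have $|V^*|\ge\max\{|O|,\gamma m\}$. Join $v\in O$ to $y\in V^*$ if $\mu^*_v(y)>0$. It suffices to find a matching that covers $O$.

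Suppose that there is none. By Hall's theorem, some $U\subseteq O$ has a neighbourhood $U'\subseteq V^*$ with $|U'|<|U|$. Put $W=V^*\setminus U'$, so that $\mu^*_v(W)=0$ for all $v\in U$.

By Lemma~\ref{lem:mass}, every $v\in U$ has $\mu^*_v(U')\ge\zeta^2$. So Lemma~\ref{lem:trap} gives $|U|>|U'|>\eta m$. Then Lemma~\ref{lem:reached} gives $|W|<\eta m$, and in particular $|O|>|V^*|-|W|\ge\gamma m/2$. By Lemma~\ref{lem:covered}, at least $|W|$ vertices $v\in O$ have $\mu^*_v(W)>0$, and none of them lies in $U$. Hence $|O|\ge|U|+|W|>|V^*|$, a contradiction.
\end{proof}

\end{document}
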